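\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ep}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Interior regularity for the relaxed energy]{Interior Regularity of Minimizers of the Relaxed Energy for Harmonic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every minimizer of the Bethuel--Brezis--Coron relaxed energy, for maps from a domain of $\R^3$ to $S^2$, is real analytic in the interior. The singular set was previously known only to have finite one-dimensional measure. We also show that a minimizing sequence of smooth maps can concentrate in the interior only along straight chords.
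\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded domain in $\R^3$ with smooth boundary, and let $\gamma$ be the restriction to $\partial\Omega$ of a map $u_0\in C^\infty(\bar\Omega,S^2)$. We denote by $W^{1,2}_\gamma$ and $C^\infty_\gamma$ the Sobolev maps and the smooth maps into $S^2$ with trace $\gamma$, and we put
\[E(u)=\int_\Omega|\nabla u|^2\,dx.\]
Weak solutions of $\Delta u+|\nabla u|^2u=0$ are called harmonic maps.

Hardt and Lin \cite{HL} found data $\gamma$ for which the minimum of $E$ on $W^{1,2}_\gamma$ is less than its infimum on $C^\infty_\gamma$. To study this infimum, Bethuel, Brezis and Coron \cite{BBC} introduced the relaxed energy
\[F(u)=E(u)+8\pi L(u),\qquad L(u)=\frac1{4\pi}\sup_{\|\nabla\xi\|_\infty\le1}\int_\Omega(D(u)-D(u_0))\cdot\nabla\xi\,dx,\]
where $D(u)=(u\cdot\partial_2u\times\partial_3u,\ u\cdot\partial_3u\times\partial_1u,\ u\cdot\partial_1u\times\partial_2u)$. They proved that $F$ is the relaxation of $E$ from $C^\infty_\gamma$. Thus the minimizers of $F$ are exactly the weak limits of minimizing sequences for $E$ in $C^\infty_\gamma$, and they are harmonic.

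Giaquinta, Modica and Sou\v cek \cite{GMS} showed that a minimizer of $F$ is smooth outside a closed set of finite $\mathcal H^1$ measure. Lin \cite{L} studied minimizing sequences for general targets. Giaquinta, Hong and Yin \cite{GHY} obtained a minimizer as a limit of minimizers $u_\varepsilon$ of $\int|\nabla u|^2+\varepsilon^2|\nabla u|^4$, and proved that it is smooth in an open set $\Omega_0$ whose complement has locally finite $\mathcal H^1$ measure.

Singularities are known to be isolated if $8\pi$ is replaced by a smaller constant (Bethuel and Brezis \cite{BB}). The same holds if one minimizes among axially symmetric maps (Hardt, Lin and Poon \cite{HLP}; Dai, Wang and Wang \cite{DWW} for higher weights). For $F$ itself, Brezis \cite[Section 4]{Br} asked whether minimizers are continuous. Rivi\`ere \cite{R} records that the bound of \cite{GMS} has not been improved, and that it is open whether $\dv D(u)=0$.

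We show that one can take $\Omega_0=\Omega$, for every minimizer.

\begin{thm}\label{main}
Every minimizer of $F$ in $W^{1,2}_\gamma$ is real analytic in $\Omega$.
\end{thm}

In particular $\dv D(u)=0$ in $\Omega$. Also, every smooth map of degree zero from $\partial B^3$ to $S^2$ is the trace of a harmonic map of finite energy which is analytic in the open ball.

We can also describe the loss of energy. A \emph{chord} is a component of the intersection of $\Omega$ with a line.

\begin{thm}\label{chords}
Let $u_j$ be a minimizing sequence for $E$ in $C^\infty_\gamma$, with weak limit $u$. There are a locally finite, possibly empty, family of disjoint chords $\Gamma_i$ and positive integers $k_i$ such that, along a subsequence,
\[|\nabla u_j|^2dx\rightharpoonup|\nabla u|^2dx+8\pi\sum_ik_i\,\mathcal H^1\llcorner\Gamma_i\]
as Radon measures in $\Omega$.
\end{thm}

Both theorems apply to the maps $u_\varepsilon$ of \cite{GHY}, which can be approximated strongly by a smooth minimizing sequence. We prove nothing at $\partial\Omega$. So the questions whether $L(u)=0$, and whether the infimum on $C^\infty_\gamma$ is attained, are reduced to the boundary but not settled.

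The proof compares $u_j$ with maps into $\C P^2$ (Section 2). This shows first that the energy near a singular point looks like a multiple of a line (Section 3). It is then carried by a thin core (Sections 4 and 5). The main step is a Harnack inequality for the thickness of the core (Section 6). It implies that a core which is pinched at one point has zero thickness nearby, and then $u$ is smooth (Section 7).

Several ideas are borrowed. Averaging over projections goes back to Coron and Gulliver \cite{CG}; see \cite{GGZ} for another reduction from $\C P^n$ to $\C P^1$. Comparison with homogeneous extensions is used as in \cite{BCL}. Our test functions are modelled on the zero modes of Aharonov and Casher \cite{AC}. The use of H\"ormander's estimate adapts Berndtsson's proof of the complex Pr\'ekopa theorem \cite{Be}. Excluding a collapse by an averaged variation was suggested by Marchal's lemma \cite{M}.

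\section{Basic set up and a comparison lemma}

For a map $v$ into $S^2$ put
\[\mu[v]=\tfrac14|\nabla v|^2,\qquad H[v]=\tfrac12D(v),\qquad T[v]=\mu[v]\,\mathrm{Id}-\tfrac12(\partial_av\cdot\partial_bv)_{a,b}.\]
For a unit vector $n$ we call $\E^n=\mu-H\cdot n$ the \emph{excess}. Since $4\E^{e_3}=|\partial_2v-v\times\partial_1v|^2+|\partial_3v|^2$, one checks that
\begin{equation}\label{alg}
\begin{gathered}
|H|\le\mu,\qquad |H-(H\cdot n)n|^2\le2\mu\E^n,\\
|Tn-H|\le C\E^n,\qquad |T-\mu\,n\otimes n|\le C(\mu\E^n)^{1/2}.
\end{gathered}
\end{equation}

Fix a minimizing sequence $u_j\rightharpoonup u$ in $C^\infty_\gamma$, and write $\mu_j=\mu[u_j]$, and so on. Along a subsequence, $\mu_j,H_j,T_j$ converge to measures $\mu,H,T$ in $\Omega$ which satisfy \eqref{alg}. We use the following known facts; see \cite{GMS}, \cite{L} and \cite[Section 2]{GHY}.

(A) We have $\dv H=0$, $\dv T=0$ and $\dv(u\times\nabla u)=0$. The last two identities come from variations in the domain and rotations of the target. Hence $r^{-1}\mu(B_r(x))$ is nondecreasing, and its increments control the radial derivatives. Its limit as $r\to0$ is denoted by $4\pi\Theta(x)$.

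(B) There is an integer rectifiable $1$-current $\mathcal L$ with $\mu=\mu[u]+2\pi\|\mathcal L\|$ and $H=H[u]+2\pi\mathcal L$.

(C) There is $m_0>0$ such that, if $\mu(B_r(x))\le m_0r$, then in $B_{r/2}(x)$ the map $u$ is smooth, $\mathcal L=0$, $u_j\to u$ strongly in $W^{1,2}$, and $r^2|\nabla u|^2\le Cr^{-1}\mu(B_r(x))$.

Points lying in such a ball $B_{r/2}(x)$ are called \emph{regular}. Let $\rr(x)$ be the largest $r$ such that $\mathcal L=0$ and $|\nabla u|\le1/r$ in $B_r(x)$. After decreasing $m_0$, we have $\mu(B_r(x))\ge m_0r$ for $r>2\rr(x)$. By degree theory and the isoperimetric inequality on $S^2$, we also have:

(Q) If the boundary of a disc $D$ consists of regular points, the flux of $H$ through $D$ lies within $C(\int_{\partial D}|\nabla u|)^2$ of $2\pi\mathbb Z$.

We identify $S^2$ with $\C P^1$. Let $\mathbf p$ be the probability measure on $\C^2$ with density $6\pi^{-2}(1+|c|^2)^{-4}$.

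\begin{lem}\label{proj}
Let $v=[\phi]$, where $\phi$ is a smooth map of an open subset of $\R^3$ into $S^3\subset\C^2$. Let $A=\nabla\phi\cdot i\phi$, and let $g\ge0$ be locally Lipschitz. Then $v_c=[\phi+gc]$ is locally Lipschitz for almost every $c\in\C^2$, and almost everywhere
\[\int\mu[v_c]\,d\mathbf p(c)=\frac{\mu[v]}{1+g^2}+\frac{|\nabla g|^2+g^2|A|^2}{(1+g^2)^2}.\]
\end{lem}

\begin{proof}
The image of $\{g>0\}$ under $-\phi/g$ is a null set in $\R^4$. This gives the first assertion.

In $\R^4$ we have $\Delta^2\log|w|^2=-16\pi^2\delta_0$ and $\Delta^2\log(1+|w|^2)=-96(1+|w|^2)^{-4}$. Hence
\[\int\log|w+hc|^2d\mathbf p(c)=\log(|w|^2+|h|^2)+\text{const}\qquad(w\in\C^2,\ h\in\C\setminus\{0\}).\]
Take Levi forms, pull back by $\Phi=(\phi,g)$, and take traces. The left side gives the mean of $\mu[v_c]$. The right side gives $|\Phi|^{-2}|\nabla\Phi|^2-|\Phi|^{-4}|\langle\nabla\Phi,\Phi\rangle|^2$. Since $|\nabla\phi|^2=\mu[v]+|A|^2$, this is the stated expression. On $\{g=0\}$ the formula is trivial.
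\end{proof}

On a contractible domain, every smooth $A$ with $\curl A=H[v]$ arises, up to sign, from a lift $\phi$. Put $V_0(\xi)=(1+e^{2\xi})^{-1}$ and $W_0=-V_0'/2$. For $0<p\le2$ put
\[V(\xi)=\int_0^\infty e^{-pa}V_0(\xi-a)\,da,\qquad W=-\tfrac12V',\qquad G(\xi)=2\int_\xi^\infty V,\qquad\Psi=-\log G.\]
Suppose $e^{-\xi}$ is Lipschitz with compact support in a contractible subdomain where $\curl A=H_j$. Use Lemma \ref{proj} with $g=e^{a-\xi}$, and integrate in $a$. Since $u_j$ is minimizing,
\begin{equation}\label{basic}
\int V(\xi)\,d\mu_j\le\int W(\xi)\big(|\nabla\xi|^2+|A|^2\big)\,dx+o(1)\qquad(j\to\infty),
\end{equation}
uniformly in $\xi$ and $A$.

The following properties of the weights are elementary. We have $0<W\le V\le G\le C(1+\xi_-)V$, $|W'|\le2W$ and $W\le Ce^{2\xi}$. For $\xi\ge0$, $V$ is comparable to $e^{-p\xi}$ if $p<2$, and to $(1+\xi)e^{-2\xi}$ if $p=2$. The functions $V,W,G$ are convolutions of log-concave functions, hence log-concave. So
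\begin{equation}\label{wts}
\Psi''\ge0,\qquad 0<\Psi'\le2,\qquad G\Psi'=2V,\qquad G(\Psi'^2-\Psi'')=4W.
\end{equation}
If $p=2$, then $V=\frac12e^{-2\xi}\log(1+e^{2\xi})$. In this case $G=(\xi+\frac12)e^{-2\xi}+O(e^{-4\xi})$ as $\xi\to\infty$, and $\Psi''\ge\frac12\xi^{-2}$ for $\xi\ge\xi_1$, with $\xi_1$ absolute.

\section{Tangent measures}

\begin{prop}\label{tangent}
If $k=\Theta(x_0)>0$, then $k$ is an integer. Every limit of rescalings of $(\mu,H)$ at $x_0$ has the form $2\pi k\,(1,n)\,\mathcal H^1\llcorner\R n$, with $|n|=1$.
\end{prop}

\begin{proof}
\emph{Step 1.} By (A), a limit has the form $(dr\otimes\nu,\ \frac x{|x|}dr\otimes b)$ in polar coordinates. Here $|b|\le\nu$ are measures on $S^2$ with
\[\nu(S^2)=4\pi k,\qquad b(S^2)=0,\qquad\int x\,d\nu=0.\]
By (C), the rescalings of $u$ converge smoothly off finitely many rays, to a map $w(x/|x|)$. The map $w$ is harmonic with finite energy, so it extends to a holomorphic or antiholomorphic map of $S^2$. Thus $\nu-\mu[w]$ and $b\mp\mu[w]$ are finite sums of atoms. By (Q), the atoms of $b$ have masses in $2\pi\mathbb Z$.

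Take a diagonal sequence $v_i$ of rescalings of the $u_j$ which converges to this limit and is minimizing up to $o(1)$. By Fubini's theorem we can choose spheres, of radii in $(\frac12,1)$, on which the restrictions $w_i$ of $v_i$ satisfy the following. They converge to $w$ in $W^{1,2}_{\rm loc}$ off the atoms, and $\nu_i=\mu[w_i]$ has mass $4\pi k_i$, with $k_i\to k'\le k$. Their flux densities $b_i$ converge to $b$, because $\dv H[v_i]=0$ and $\partial_rv_i\to0$ in $L^2$ on the shell.

The measures $\nu_i^\pm=\frac12(\nu_i\pm b_i)\ge0$ have mass $2\pi k_i$. Let $\nu^\pm$ be their limits, and put
\[\varphi_i^\pm(x)=\frac1{2\pi}\int\log\frac{|x-y|}2\,d\nu_i^\pm(y)\le0,\qquad\varphi_i=\varphi_i^++\varphi_i^-.\]
Define $\varphi^\pm$ and $\varphi$ in the same way. On $S^2$ we have $\Delta\varphi_i^\pm=\nu_i^\pm-k_i/2$.

\emph{Step 2.} Rescale the chosen sphere to $\partial B_R$. The map $w_i$ has a lift with $|A|=|\nabla(\varphi_i^+-\varphi_i^-)|$. Apply Lemma \ref{proj} to its homogeneous extension, with $g=e^{-\xi}$, where
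\[\xi=N\log s+\varphi_i,\qquad s=\frac r{1-r/R},\qquad N\ge1.\]
Almost all the resulting maps are Lipschitz in $B_R$, and they agree with $v_i$ on $\partial B_R$. On each sphere, $\int V_0(\xi)\nu_i=\int(2W_0(\xi)|\nabla\varphi_i|^2+k_iV_0(\xi))$. Minimality therefore gives
\[4\pi(k-k_i)R-o(1)\le\int_0^\infty\!\!\int_{S^2}\Big(N^2W_0(\xi)-\frac{4W_0(\xi)\nabla\varphi_i^+\cdot\nabla\varphi_i^-+k_iV_0(\xi)}{(1+s/R)^2}\Big)\,ds.\]

Suppose that all atoms of $\nu^++\nu^-$ have mass less than $2\pi N$. Then we can let $i\to\infty$. Indeed, the first term is $c_NN^2\int e^{-\varphi_i/N}$, where $c_N=\int_0^\infty W_0(N\log s)\,ds$. It converges, because Jensen's inequality makes $e^{-\varphi_i/N}$ uniformly integrable. The last term converges by bounded convergence.

After integration in $s$, the weight of $\nabla\varphi_i^+\cdot\nabla\varphi_i^-$ is at most $C_Re^{\varphi_i/N}$. Testing the equation shows that $\int e^{\varphi_i^\pm/2N}|\nabla\varphi_i^\pm|^2\le C$. So the set $\{\varphi_i<-M\}$ contributes $O(e^{-M/2N})$. For large $i$ this set contains a fixed neighbourhood of the atoms. Away from the atoms $\nu_i^\pm$ converge in $L^1$, so the truncations of $\varphi_i^\pm$ converge in $W^{1,2}$.

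Now let $R\to\infty$. Near an atom of only one of $\nu^\pm$ we have $\nabla\varphi^+\cdot\nabla\varphi^-=O(1/\mathrm{dist})$. Near a common atom this product is positive and not integrable. Since $\int_0^\infty V_0(N\log s)\,ds=2Nc_N$, we get
\begin{equation}\label{cone}
\limsup_{R\to\infty}4\pi(k-k')R\le-c_N\int_{S^2}e^{-\varphi/N}\big(4\nabla\varphi^+\cdot\nabla\varphi^-+2k'N-N^2\big).
\end{equation}
Take $N$ large. It follows that $k'=k$ and that there is no common atom. Hence $\nu^++\nu^-=|b|$. This measure has the same mass as $\nu\ge|b|$, so $\nu=|b|$, and $k$ is an integer.

\emph{Step 3.} Suppose that $\nu$ is not a pair of antipodal atoms. Since $\int x\,d\nu=0$, every atom then has mass less than $2\pi k$. So we may take $N=k$ in \eqref{cone}. With $f^\pm=e^{-\varphi^\pm/k}$ this gives
\begin{equation}\label{neg}
\int_{S^2}\big(\nabla f^+\cdot\nabla f^-+\tfrac14f^+f^-\big)\le0.
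\end{equation}

For $s<1$ and $|x|\le1$, put $f_s^\pm(x)=\exp\big(-\frac1{2\pi k}\int\log\frac{|sx-y|}2\,d\nu^\pm(y)\big)$. We have $\Delta\log|x-y|=|\nabla\log|x-y||^2$ in $\R^3$. Therefore $-\Delta f_s^\pm/f_s^\pm$ is the variance of $\nabla_x\log|sx-y|$ with respect to $\nu^\pm/2\pi k$. It is nonnegative. Near $x=0$ it is bounded below as $s\to1$, because $\nu^\pm$ is not a point mass. Moreover $\partial_r\log|sx-y|\le\frac12$ for $|x|=1$.

Let $\mathcal D$ be the Dirichlet-to-Neumann operator of the ball plus $\frac12$, so that $\mathcal D^2=-\Delta_{S^2}+\frac14$. With $P$ the Poisson kernel,
\[\mathcal Df_s^\pm=(\partial_r+\tfrac12)f_s^\pm-\int_{B_1}P(y,\cdot)\Delta f_s^\pm(y)\,dy\ge c>0.\]
Hence $\int(\nabla f_s^+\cdot\nabla f_s^-+\frac14f_s^+f_s^-)=\int\mathcal Df_s^+\,\mathcal Df_s^-\ge4\pi c^2$. The singularities of $f^+$ and $f^-$ lie at different points and have order less than one. So we can let $s\to1$, and we contradict \eqref{neg}.
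\end{proof}

\section{Structure of the energy near a line}

We write $x=(z,t)\in\C\times\R$, and $D_r$ for discs in $\C$. Fix an integer $k\ge1$, a small $\beta>0$, and then a small $\delta>0$. Put $\alpha=1-\beta$. We write $\delta'$ for quantities which tend to $0$ with $\delta$ when $k$ and $\beta$ are fixed. Constants $C_0,c_0$ depend only on $k$.

A ball $B_r(y)$ is called \emph{flat} if there is a line $\Gamma$, with direction $n$ and not necessarily meeting the ball, such that
\[\Big|\int f\,d\mu-2\pi k\int_\Gamma f\Big|+\Big|\int f\,dH-2\pi kn\int_\Gamma f\Big|\le\delta r^2\]
for all $1$-Lipschitz $f$ supported in $B_r(y)$. In $B_{r/2}(y)$, the measure $\E^n$ then has mass at most $\delta'r$. So has the part of $\mu$ at distance more than $\delta'r$ from $\Gamma$. By H\"older's inequality, $r^{q-3}\int_{B_{r/2}(y)}|\nabla u|^q\le\delta'$ for each fixed $q<2$.

We say that the measures are in \emph{normal position} if $B_{400}$ is flat, with a line $\delta'$-close to the oriented $t$-axis. A ``ball'' then means one with centre in $B_{100}$ and radius at most $100$. By (A), $\mu(B_r)\le C_0r$ for all balls.

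\begin{lem}\label{neck}
Assume normal position. Let $|t|\le10$, let $\rho>0$ be small, and suppose that every ball $B_r(y)$ with $r\ge\rho+\delta|y_3-t|^3$ is flat. Then there is $z_*(t)$ such that, with $d=|z-z_*(t)|$ and $C=C(k,\beta,\delta)$, the following hold.

{\rm(i)} For $r\ge C\rho$, the line of $B_r(z_*(t),t)$ passes within $\delta'r$ of the centre, and its direction is within $\delta'$ of $e_3$.

{\rm(ii)} For $d\ge C\rho$ we have $\rr(z,t)\ge c_0d$ and $|\nabla u(z,t)|\le\delta'd^{-\beta}+C\rho^\alpha d^{-1-\alpha}$.

{\rm(iii)} For $d\ge C\rho$, every ball with centre $(z,t)$ is flat.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $q=2/(1+\alpha)$, $y\in B_{50}$ and $S(r)=(r^{q-3}\int_{B_r(y)}|\nabla u|^q)^{1/q}$. We claim that, for $r\le1$ and $|y_3-t|\le100r$,
\begin{equation}\label{decay}
S(r)\le\delta'r^\alpha+C(k,\beta)(\rho/r)^\alpha.
\end{equation}
Put $\rho_r=\rho+C_0\delta r^3$; we may assume $\rho_r\le r$. Let $\bar u$ be the mollification of $u$ at scale $\rho_r$. By flatness, $\bar u$ agrees on $B_r(y)$ with a function of BMO norm at most $\delta'$. Also $\int_{B_r(y)}|u-\bar u|^2\le C\rho_r^2r$.

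Subtract from $u$ its mean and cut it off. This gives $\tilde u$, supported in $B_r(y)$, with $\nabla\tilde u=\nabla u$ in $B_{r/2}(y)$. Let $\mathbb P$ be the projection onto divergence-free fields, so that $\mathbb P\nabla\tilde u=0$. Write
\[u\times\nabla\tilde u=\bar u\times\nabla\tilde u+(u-\bar u)\times\nabla\tilde u.\]
For the first term we use the commutator estimate $\|[\mathbb P,b]f\|_q\le C\|b\|_{\rm BMO}\|f\|_q$ of \cite{CRW}. For the second we use H\"older's inequality with the exponents $2/\alpha$ and $2$. We obtain
\[r^{1-3/q}\|\mathbb P(u\times\nabla\tilde u)\|_q\le\delta'S(r)+C(\rho_r/r)^\alpha.\]
By (A), $(1-\mathbb P)(u\times\nabla\tilde u)$ is harmonic in $B_{r/2}(y)$. As $|u\times\nabla u|=|\nabla u|$, we get
\[S(\vartheta r)\le(C\vartheta+C_\vartheta\delta')S(r)+C_\vartheta(\rho_r/r)^\alpha.\]
Choose $\vartheta$, and then $\delta$, so that the bracket is at most $\frac12\vartheta^\alpha$. Iterating from $S(1)\le\delta'$ gives \eqref{decay}.

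\emph{Step 2.} Start with $r=100$ and $z_r=0$. Let $(z_{r/2},t)$ be the point where the line of $B_r(z_r,t)$ meets the plane at height $t$. Continue as long as $r\ge C\rho$ and the direction $n_r$ of the line is within $1/100$ of $e_3$. The lines at consecutive scales are $\delta'$-close.

Consider the points of $B_{r/2}(z_r,t)$ at distance at least $r/100$ from the line. They satisfy $\rr\ge c_0r$, by (C). At such points \eqref{decay} and elliptic estimates give $r|\nabla u|\le\min(\delta',\ \delta'r^\alpha+C(\rho/r)^\alpha)$.

Let $P_r$ be the flux of $T$ through a horizontal section of a tube of radius $r/10$ about the line, taken with smooth cutoffs. By flatness and \eqref{alg}, $|P_r-2\pi kn_r|\le\delta'$. Since $\dv T=0$, the difference $P_r-P_{r/2}$ involves only the values of $T$ at the points just considered. Hence
\[|P_r-P_{r/2}|\le\min\big(\delta',\ Cr^{2\alpha}+C(\rho/r)^{2\alpha}\big).\]
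The sum over all scales is at most $\delta'$. So $|n_r-e_3|\le\delta'$, and the construction continues down to $r\approx C\rho$. Let $z_*$ be the last $z_r$. Then (i) and (ii) hold; for $d\ge1$, (ii) follows from normal position. For (iii), by (ii) a ball of radius $r\le\rho$ has mass at most $\delta r/2$ if $C$ is large.
\end{proof}

Until the end of Section 6 we make the following assumption.

\smallskip
\noindent(F) The measures are in normal position, and $\rho(t)=\ep^{\lambda(t)}$ with $\lambda:\R\to[\lambda_0,1]$. Every ball $B_r(y)$ with $r\ge\rho(y_3)$ is flat.
\smallskip

Here $\lambda_0>0$ is fixed, and $\beta$ is small in terms of $k$ and $\lambda_0$. We let $\ep\to0$, keeping the Lipschitz constant of $\lambda$ bounded, and we put $\ell=\log(1/\ep)$. Constants $C$ may depend on everything except $\ep$. The symbol $\ep^c$ stands for a positive power which depends only on $k$ and $\lambda_0$. Finally,
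\[a\preceq b\quad\text{means}\quad a\le\ep^{-C_0\beta}b\ \text{ for small }\ep.\]

Note that $\rho$ varies by at most a factor $2$ on intervals of length $1/(C\ell)$. So Lemma \ref{neck} applies at each height, with $2\rho(t)$ in place of $\rho$. By (i) and (ii), we may move $z_*$ by $O(\rho)$ so that it is smooth and $|z_*'|\le C_0$. We call its graph the \emph{core}.

Put $R(t)=\rho(t)^{1/2}$ and $R_0=\ep^{\lambda_0/4}$. Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $d\ge C\rho$ we have
\begin{gather}
\mu\le\delta'd^{-2\beta}+C\rho^{2\alpha}d^{-2-2\alpha}\preceq1+\rho^2d^{-4},\label{mu}\\
\int_{|z-z_*|\le d}H_3\,dz=2\pi k+O\big(d^{2\alpha}+(\rho/d)^{2\alpha}\big).\label{flux}
\end{gather}
The second formula follows from (Q).

We now pass to coordinates whose planes are orthogonal to the momentum of the core. In these coordinates $\mu_j$ and $H_j=(H_{j,\perp},H_{j,3})$ are defined by the formulas of Section 2, with coordinate derivatives and the measure $dz\,dt$. We put $\E=\mu-H_3$. We still have $\dv H=0$.

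\begin{lem}\label{frame}
There are smooth coordinates $(z,t)\in D_5\times(-8,8)$ in which the metric is $|dz|^2+J^2dt^2$, where $J=1-\kappa(t)\cdot z$ and $|\kappa|\preceq R$. In them the core is a graph with $|z_*|\le R_0/2$ and $|z_*'|\le C_0$. The estimates \eqref{mu} and \eqref{flux} remain valid, and, as measures in $t$,
\begin{equation}\label{mom}
\Big|\int\chi(d/R)H_\perp\,dz\Big|\le C_0\int\chi(d/R)\,\E\,dz+\ep^{-C_0\beta}\rho.
\end{equation}
\end{lem}

\begin{proof}
In the old coordinates let $P(t)=\int\chi(d/R)Te_3\,dz$. Where $d\approx R$ we have $|T|\preceq1$. So $\dv T=0$ gives $|P'|\preceq R$. By Lemma \ref{neck}(i), $|P-2\pi ke_3|\le\delta'$.

In the same way, the moment $\int\chi(d/R)zT_{33}\,dz$ has derivative $P_\perp+O(\ep^{-C_0\beta}R)$. This moment equals $z_*P_3+O(R)$, as one sees by averaging over intervals of length $R$. Hence the core lies within $\ep^{\lambda_0/3}$ of a line with direction $P(0)$.

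Let $n(t)=P/|P|$, slightly smoothed. The planes through $(z_*(t),t)$ with normal $n(t)$ form a foliation. Take the orthogonal trajectory through $(z_*(0),0)$. Its arclength and a parallel normal frame give the required coordinates. At corresponding points of the core, the new and old $t$ are related by a map with derivative $1+O(\delta')$.

The flux of $T$ through a new section of the tube of radius $R$ differs from $P$ by at most $\ep^{-C_0\beta}R^2$, again because $\dv T=0$. So its component orthogonal to $n$ is $\preceq\rho$. Now use $|Tn-H|\le C\E^n$, and the fact that $J$ varies by at most $\ep^{-C_0\beta}R^2$ across the tube. This gives \eqref{mom}.
\end{proof}

In particular $\mu\le\delta'|z|^{-2\beta}$ for $R_0\le|z|\le5$.

\section{Localization and an excess estimate}

Let $\ep^2\le\sigma\le\ep^c$. A subscript $\sigma$ denotes convolution in $(z,t)$ with a radial mollifier supported in $B_\sigma$. We regard $H_\perp$ as the complex number $H_1+iH_2$, and write $\nabla^\perp=(-\partial_2,\partial_1)$. Let $\chi_1(z)$ and $\chi_2(z)$ be cutoffs with $1_{D_3}\le\chi_1\le1_{D_4}$ and $1_{D_1}\le\chi_2\le1_{D_2}$.

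In each plane put
\[\varphi=\tfrac1{2\pi}\log|\cdot|*(\chi_1H_{\sigma,3}).\]
For $z\in D_3$ there is $A_3$, unique up to a function of $t$, with $\curl(\nabla^\perp\varphi,A_3)=H_\sigma$. The function $U=\partial_t\varphi+iA_3$ satisfies
\begin{equation}\label{U}
2\bar\partial U=-H_{\sigma,\perp},\qquad U=-\tfrac1{2\pi z}*(\chi_1H_{\sigma,\perp})+h.
\end{equation}
Here $h$ is holomorphic, with real part $\frac1{2\pi}\log|\cdot|*(\nabla\chi_1\cdot H_{\sigma,\perp})$. We normalize $A_3$ so that $|h|\le C_0$ on $D_2$.

Splitting the kernel at radius $\ep^{11}$ shows that, for $f$ supported in $D_4$ with $|f|\le\ep^{-5}$,
\begin{equation}\label{cauchy}
\|z^{-1}*f\|_{L^2(D_4)}\le C\ell\|f\|_{L^1}+\ep^5.
\end{equation}

Let $\varphi_0=\frac12\log\big(1+(|z|^2+R_0^2)^{1/2}\big)$. Then $|\nabla\varphi_0|\le\frac12$ and $\Delta\varphi_0>0$. On $D_4$ we have $\Delta\varphi_0\ge c_0/(|z|+R_0)$. Given smooth real functions $\eta(t)>0$ and $\eta_1(t)$, define for all $z\in\C$
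\begin{equation}\label{xi}
\xi_0=\chi_2\varphi+(1-\chi_2)k\log|z|+\varphi_0-\log\eta,\qquad Y=\chi_2U-\frac{\eta'}\eta+i\eta_1.
\end{equation}
Thus $\operatorname{Re}Y=\partial_t\xi_0$.

We wish to use $\xi_0$ in \eqref{basic}. The scales below $\sigma$ will be handled by the kernel $K=\frac1{4\pi|x|}-(\frac1{4\pi|x|})_\sigma$. It is nonnegative and supported in $B_\sigma$. It satisfies $|\nabla K|\le C|x|^{-2}$, and $K\ge c/|x|$ on $B_{c\sigma}$.

\begin{lem}\label{short}
Let $\nu\ge0$ be a measure, let $w\ge0$ be nonincreasing, and let $P(y)=\int_0^\sigma s^{-2}\nu(B_s(y))\,ds$. Then
\[\int|\nabla K|(x-y)\,w(K*\nu)\,(|\nabla K|*\nu)\,dx\le C\int_0^{P(y)}w(cs)\,ds+Cw(0)\frac{\nu(B_{2\sigma}(y))}\sigma.\]
\end{lem}

\begin{proof}
Write $|\nabla K|*\nu$ as an integral in $y'$. Decompose according to the dyadic size $s$ of $\max(|x-y|,|x-y'|)$. On each piece $y'\in B_{2s}(y)$, and the two kernels integrate in $x$ to at most $C/s$. Also $K*\nu(x)\ge cQ(2s)$, where $Q(s)=\int_s^{c\sigma}r^{-2}\nu(B_r(y))\,dr$.

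For $4s\le c\sigma$ we have $\nu(B_{2s}(y))/s\le C(Q(2s)-Q(4s))$. These pieces therefore sum to at most the first term. The remaining ones give the second.
\end{proof}

In what follows $V,W,G,\Psi$ without an argument are evaluated at $\xi_0$.

\begin{lem}\label{local}
Let $I'\Subset I\subset(-7,7)$ be fixed intervals, and let $\tau\to0$ with $\sigma,|\kappa|\le\tau$. Suppose that $\xi_0\ge-C\ell$, and that $\xi_0\to\infty$ uniformly for $|z|\ge\frac12$. Suppose also that each $y\in D_1\times I$ satisfies one of the following.

{\rm(D)} $e^{\xi_0}\le C\tau$ on $B_\sigma(y)$.

{\rm(S)} $B_{4\sigma}(y)$ is regular, and on it $\sigma^2\mu\le C\tau^2$ and $\sigma|\nabla\xi_0|\le C\tau$.

\noindent Then there is $\zeta:I\to[0,1]$, equal to $1$ on $I'$, such that
\begin{align*}
\int_I\zeta\int_{D_{1/4}}V\E_\sigma\le{}&\int_I\zeta\int_{D_1}(W|Y|^2+C_0V)+C\tau\int_I\int_{D_2}V(\E_\sigma+|Y|^2+1)\\
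&+\frac{C\ell^2}\tau\Big(\sigma^2+\int_{I\setminus I'}\int_{D_2}V\Big).
\end{align*}
\end{lem}

\begin{proof}
\emph{Step 1: cutoffs.} Let $\varsigma_\tau(s)$ be $0$ for $s\ge\tau$, $\tau/s-1$ for $0<s<\tau$, and $+\infty$ for $s\le0$. Put
\[\varsigma=\varsigma_\tau(b_+-t)+\varsigma_\tau(t-b_-)+\varsigma_{1/8}(b_0-|z|).\]
Here $b_0$ is uniformly distributed in $(\frac34,\frac78)$. The points $b_\pm$ are uniformly distributed in fixed intervals inside the two components of $I\setminus\bar{I'}$. We write $\mathbb E$ for the average over these parameters.

The \emph{caps} are the sets where one of the first two terms is positive and finite. Let $\zeta(t)$ be the probability that both terms vanish. A given point lies in a cap with probability at most $C\tau$. A change of variables shows that, for real $x$,
\begin{equation}\label{caps}
\begin{gathered}
\mathbb E\,[1_{\rm caps}W(x+\varsigma)]\le C\tau\min\big(V(x),(1+x_-)^{-2}\big),\\
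\mathbb E\,[W(x+\varsigma)|\partial_t\varsigma|^2]\le C\tau^{-1}(V(x)+x_-^2).
\end{gathered}
\end{equation}
The lateral cutoff satisfies the same bounds with $\frac18$ in place of $\tau$.

\emph{Step 2: completing the square.} Apply \eqref{basic} with
\[\xi=\xi_0-K*\mu_j+\varsigma,\qquad A=A_{0,j}+\curl(K*H_j).\]
Here $A_{0,j}$ is the potential $(\nabla^\perp\varphi,A_3+\eta_1)$ formed from $H_{j,\sigma}$; it converges smoothly as $j\to\infty$. Thus $\curl A=H_j$. Put $a=A_\perp-\nabla^\perp\xi$. In each plane $\nabla J$ is constant, and $V(\xi)\nabla\xi$ has integral zero. So an integration by parts gives
\[\int JW(\xi)(|A_\perp|^2+|\nabla_z\xi|^2)=\int JW(\xi)|a|^2+\int JV(\xi)H_{j,3}+\int V(\xi)\,a\cdot\nabla^\perp J.\]
The energy density is at least $JH_{j,3}+(1-C\tau)\E_j$. Therefore
\begin{equation}\label{sq}
(1-C\tau)\int V(\xi)\,d\E_j\le(1+C\tau)\int W(\xi)|\mathcal V|^2+C\tau\int V(\xi)|a|+o(1),
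\end{equation}
where $\mathcal V=(a,\ \partial_t\xi+iA\cdot e_3)$.

Up to $o(1)$ we have $\mathcal V=\mathcal V_0+\mathcal V_1$. Here $\mathcal V_0=(-\nabla^\perp(\varphi_0+\varsigma),\ Y+\partial_t\varsigma)$, and $\mathcal V_1$ collects the terms containing $K$. Write $\mu_j=H_{j,3}+\E_j$. The terms in $H_{j,3}$ cancel in $a$, and in $\partial_t\xi$ we use $\partial_tH_{j,3}=-\dv H_{j,\perp}$. Hence
\[|\mathcal V_1|\le C|\nabla K|*(\mu_j\E_j)^{1/2},\qquad|\mathcal V_1|^2\le C(|\nabla K|*\mu_j)(|\nabla K|*\E_j).\]
We use $|\mathcal V|^2\le(1+\tau)|\mathcal V_0|^2+2\tau^{-1}|\mathcal V_1|^2$ outside the caps, and $|\mathcal V|^2\le2|\mathcal V_0|^2+2|\mathcal V_1|^2$ in them. Then we apply $\mathbb E$ and let $j\to\infty$.

\emph{Step 3: the terms in $\mathcal V_1$.} By Fubini's theorem these are bounded by the integral, with respect to $d\E_j(y)$, of the quantity in Lemma \ref{short} with $\nu=\mu_j$. For $w(s)$ we take the supremum, over $x\in B_\sigma(y)$ and $s'\ge s$, of the average of $W(\xi_0(x)-s'+\varsigma(x))$ times the coefficient $2\tau^{-1}$ or $2$. It is integrable, by \eqref{caps}.

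At points of type (D) we have $w(s)\le C\tau(1+s)^{-2}$, and $V$ is bounded below. Near points of type (S), $\mu_j$ and $\E_j$ converge in $L^1$. There the limit of $P$ is at most $C\tau^2$, and $w\le CV/\tau$ on $[0,C\tau^2]$. In both cases the limit is at most $C\tau\int V\,d\E$.

\emph{Step 4: the other terms.} We have $K*\mu_j\to K*\mu$ in $L^2$, and $\int(K*\mu)^2\le C\sigma^2$ because $\mu(B_r)\le C_0r$. At points of type (S), $K*\mu\le C\tau^2$. At points of type (D), $V$ is within a factor $1+C\tau^2$ of its supremum, and $W\le C\tau^2$ at all smaller arguments. Recall also that $W$ is decreasing for large arguments.

So in the limit $V(\xi)\le CV$ everywhere, and $W(\xi)\le W+C\tau V$ outside the caps. With \eqref{caps}, it follows that the terms in $\mathcal V_0$ are bounded by the right side of the lemma. The last term there accounts for $\partial_t\varsigma$.

The last integral in \eqref{sq} contributes at most
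\[C\tau\int V+C\tau\sigma\int V(\mu\E)^{1/2}\le C\tau\int V(1+\E)+C\sigma^2.\]
On the left of \eqref{sq}, $V(\xi)\ge V$ where $\varsigma=0$. Finally, $V$ varies by a factor at most $1+C\tau$ on balls of radius $\sigma$, and $\zeta$ is Lipschitz. So $\E$ may be replaced by $\E_\sigma$.
\end{proof}

\begin{prop}\label{excess}
We have $\displaystyle\int_{D_4\times(-6,6)}(\rho+d)^{-2}\,d\E\preceq1$.
\end{prop}

\begin{proof}
It suffices to work on an interval where $\lambda$ oscillates by less than $\beta$. Let $\rho$ now denote the maximum of $\rho(t)$ there. Take
\[\tau=\ep^{C_1\beta},\quad\sigma=\rho/\tau,\quad r=\rho/\tau^3,\quad p=2/k,\quad\eta=r^k,\quad\eta_1=0,\]
with $C_1=C_1(k)$ to be chosen. Until the last sentence, the constants $C_0$ do not depend on $C_1$.

By \eqref{mu} and \eqref{flux}, on $D_2$ we have
\[\Big|\xi_0-k\log\frac{d+\sigma}r\Big|\le C_0,\qquad|U|+|\nabla_z\xi_0|\le\frac C{d+\sigma}.\]
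So (D) holds where $d\le\tau r$, and (S) holds elsewhere. Moreover
\[c_0\frac{r^2}{(r+d)^2}\le V\preceq\frac{r^2}{(r+d)^2},\qquad W\le C_0\min\Big(\frac{(d+\sigma)^2}{r^2},\frac rd\Big).\]
Put $\I(t)=\int_{D_2}r^2(r+d)^{-2}\E_\sigma\,dz$.

Split $\chi_1H_{\sigma,\perp}$ into parts $f_1,f_2,f_3$, supported in $\{d\le4\sigma\}$, $\{4\sigma<d\le2R\}$ and $\{d>2R\}$. By \eqref{alg}, \eqref{mu} and the Cauchy--Schwarz inequality,
\[\|f_1\|_{L^1}\le C_0\I^{1/2},\qquad\|f_2\|_{L^1}+\int_{4\sigma<d\le2R}\E_\sigma\,dz\preceq\tau\I^{1/2},\qquad|f_3|\preceq1.\]
By Lemma \ref{neck}(i), $\int_{d\le4\sigma}\E_\sigma\,dz\le\min(\delta',C_0\I)$. So \eqref{mom} shows that $m=\int f_1\,dz$ satisfies
\[|m|^2\le\delta'\I+\ep^{-C_0\beta}(\tau^2\I+\rho^2).\]

For $d\ge8\sigma$ we have $|z^{-1}*f_1|\le C_0|m|/d+C_0\sigma\I^{1/2}/d^2$. For $d\le8\sigma$ we use $W\le C\tau^4$ and \eqref{cauchy}. We also use \eqref{cauchy} for $f_2$. This gives
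\[\int_{D_1}W|U|^2dz\le\delta'\I+\ep^{-C_0\beta}(\tau^2\I+r^2),\qquad\int_{D_2}V|U|^2dz\preceq\I+r^2.\]

Apply Lemma \ref{local}, and absorb the term $\delta'\I$ on the left. For fixed intervals $I'\Subset I$ we find
\[\int_{I'}\I\,dt\le\ep^{-C_0\beta}\Big(\tau\int_I\I\,dt+\frac{r^2}\tau\Big).\]
Choose $C_1$ so that $\ep^{-C_0\beta}\tau\le\tau^{1/2}$. Start from $\int\I\,dt\le C$, and iterate $O(1/\beta)$ times. We obtain $\int\I\,dt\le\tau^{-2}r^2$. Since $r\preceq\rho(t)$ with a new constant, the proposition follows.
\end{proof}

\section{A Harnack inequality via H\"ormander's estimate}

Let $I\subset(-5,5)$ be a fixed interval. In addition to (F), we assume the following for all $y$ with $y_3$ in a neighbourhood of $\bar I$.

\smallskip
\noindent(H) Either $\rho(y_3)\le\ep^{1-4\beta}$, or $k=1$ and $\rr(y)\ge\ep^{4\beta}\rho(y_3)$.
\smallskip

Up to the constant in the exponent, this condition is the same in the old and new coordinates. We take $\sigma=\ep^{5/4}$ and put $\chi_0=\chi(|z|/R_0)$.

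\begin{lem}\label{slice}
For every $t$ near $\bar I$ we have $\int\chi_0\E_\sigma\,dz\le\ep^c$.
\end{lem}

\begin{proof}
Let $c_1>0$ be small in terms of $\lambda_0$. The region $d\ge\rho\ep^{-c_1}$ contributes at most $\ep^c$, by \eqref{mu}. By Proposition \ref{excess}, the remaining region, over the heights within $\rho$ of $t$, has excess $\preceq\rho^2\ep^{-2c_1}$.

If $\rho\preceq\ep$, we divide this by $\sigma$ and are done. Otherwise the density $\E^{n(t)}$, which is comparable to $\E$, has Lipschitz constant $\preceq\rho^{-3}$, by (H). If it equals $h\rho^{-2}$ at some point, then $h^4\rho\preceq\rho^2\ep^{-2c_1}$. So the region contributes at most $Ch\ep^{-2c_1}\le\ep^c$.
\end{proof}

By \eqref{flux}, $\int\chi_0\mu_\sigma\,dz=2\pi k+O(\ep^c)$. By \eqref{alg}, $\int\chi_0|H_{\sigma,\perp}|\,dz\le\ep^c$. Let $\nu_t$ be the probability measure proportional to $\chi_0\mu_\sigma(\cdot,t)$. From $\partial_tH_3=-\dv H_\perp$ we get
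\begin{equation}\label{inv}
\Big|\int f\,d\nu_t-\int f\,d\nu_{t'}\Big|\le\ep^c\big(\|f\|_\infty+|t-t'|\,\|\nabla f\|_\infty\big).
\end{equation}
On $D_2$ we have
\begin{equation}\label{pot}
\varphi=k\int\log|z-z'|\,d\nu_t(z')+b(t)+O(|z|)+o(1),\qquad|b|\le C_0.
\end{equation}
With \eqref{mu}, this gives $\varphi\le k\log(d+\rho)+C$ everywhere, and $\varphi\ge k\log d-C$ for $d\ge C\rho$. In the second case of (H) it also gives $\varphi\ge\log(d+\rho)-C_0\beta\ell$.

Put $\delta_1=\delta/(200k)$. We choose $p$, a function $\Lambda\ge0$ and a number $M$ as follows.
\begin{itemize}
\item If $k=1$, take $p=2$, $\Lambda(\xi)=(\xi-\xi_1)_+/\ell$ and $M=\ep^2\ell^2$.
\item If $k\ge2$, take $2<pk<\min(3,2/(1-\delta_1))$ and $M=\ep^2$. Take $\Lambda$ smooth, not identically zero, and compactly supported in an interval where $\Psi''>0$.
\end{itemize}
For $k\ge2$, constants $C_0$ which do not occur in exponents may now also depend on $p$ and $\Lambda$. Define
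\[\M(t)=\int_\C G\,dz,\qquad\av\Lambda(t)=\frac1\M\int_\C G\,\Lambda(\xi_0)\,dz.\]
The number $\M(t)$ increases from $0$ to $\infty$ with $\eta(t)$. So it can be prescribed by the choice of $\eta$.

\begin{prop}\label{harnack}
Let $\eta$ be determined by $\M=M$, and let $I'\Subset I$ be a fixed interval. For small $\ep$,
\[\int_{I'}|\av\Lambda'|^2dt\le C_0/\operatorname{dist}(I',\partial I).\]
\end{prop}

\begin{proof}
Let $\tau=\ep^{C_2\beta}$, with $C_2=C_2(k)$ to be chosen. Let $I'\Subset I''\Subset I$. Take a smooth $f:I\to[\tau,1]$ with $f=1$ on $I'$, $f=\tau$ off $I''$, and $\int f'^2\le C_0/\operatorname{dist}(I',\partial I)$. We determine $\eta$ by $\M=Mf^2$; this does not change it on $I'$. We determine $\eta_1$ by $\int V\operatorname{Im}Y\,dz=0$. Then
\begin{equation}\label{mean}
\int_\C VY\,dz=-\tfrac12\M'.
\end{equation}

\emph{Step 1: a priori bounds.} The upper bound for $\varphi$ gives $\eta^{1/k}\preceq\ep$. Since $G$ is convex and decreasing, \eqref{pot} and Jensen's inequality give $\M\le C\eta^{2/k}(1+\log^2\eta)$. So $f\ep\preceq\eta^{1/k}$. The lower bounds for $\varphi$ now yield
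\[V\preceq\ep^2(\rho+d)^{-2}\quad\text{on }D_2.\]
Also $\xi_0\ge-C\ell$, whence $\int V\le\M\le C\ell\int V$. Moreover $\av{\Lambda'^2/\Psi''}\le C_0$. For $k=1$ this holds because $\xi_0\le2\ell$ on $D_2$, while $G$ decays like a power of $|z|$ outside.

Let $X(t)^2=1+\int_{D_4}(\rho+d)^{-2}\E_\sigma\,dz$. By Proposition \ref{excess}, $\int_IX^2\preceq1$. By \eqref{alg} and \eqref{mu}, the part of $H_{\sigma,\perp}$ in $\{d\le R\}$ has $L^1$ norm $\preceq\rho X$. The rest is pointwise $\preceq1$. So \eqref{U} and \eqref{cauchy} give $\int_{D_2}V|U|^2dz\preceq\ep^2X^2$.

By \eqref{mean}, $\int V|Y|^2\le\int V|\chi_2U|^2+\M'^2/(4\int V)$. Therefore
\begin{equation}\label{apriori}
\int_I\int_\C V\big(1_{D_2}\E_\sigma+|Y|^2+1\big)\preceq\ep^2,
\end{equation}
with an exponent independent of $C_2$.

\emph{Step 2: the hypotheses of Lemma \ref{local}.} We have $\|z^{-1}*g\|_\infty^2\le C\|g\|_1\|g\|_\infty$. Hence $|U|\le\ep^c/\sigma$. By \eqref{mean}, also $|Y|\le\ep^c/\sigma$. So (S) holds at points with $\rr(y)\ge\ep^{9/8}$.

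Suppose $\rr(y)<\ep^{9/8}$. Then $\rho\preceq\ep$, by (H). Also $\mu(B_r(y))\ge m_0r/2$ for $r=4\ep^{9/8}$. By \eqref{inv}, for $|t-y_3|\le\sigma$, the measure $\nu_t$ gives mass at least $c_0$ to the disc of radius $2r$ about $y$. So on $B_\sigma(y)$, by \eqref{pot},
\[\xi_0\le k\big(c_0\log r+(1-c_0)\log\rho\big)+C-\log\eta\le-\tfrac{c_0}{8}\ell+(C_0+kC_2)\beta\ell.\]
This gives (D) for small $\beta$.

We apply Lemma \ref{local} with $I''$ in place of $I'$. By \eqref{apriori}, its second term is $o(M)$ if $C_2$ is large. Its third term is at most $C\ell^2\tau^{-1}(\sigma^2+\tau^2M)=o(M)$. Thus
\begin{equation}\label{lower}
\int_I\zeta\int_\C\big(W|Y|^2-\chi_0V\E_\sigma\big)\ge-C_0M.
\end{equation}

\emph{Step 3: H\"ormander's estimate.} Fix $t$, and let all derivatives be taken in $z$. On the annulus $D_2\setminus D_1$ we have $|U|\le C_0$, and $\varphi-k\log|z|$ is $\delta'$-small in $C^1$. For $|z|\ge R_0$ we have $\mu_\sigma\le\delta'|z|^{-2\beta}$. Hence
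\[\Delta\xi_0\ge\chi_0H_{\sigma,3}+\tfrac12\Delta\varphi_0,\qquad|2\bar\partial Y|\le\chi_0|H_{\sigma,\perp}|+C_0(\Delta\varphi_0)^{1/2}.\]
Put $\psi=\chi_2\cdot\frac1{2\pi}\log|\cdot|*(2\chi_0\E_\sigma)$ and $\Phi=\Psi(\xi_0)+\psi$. By Lemma \ref{slice}, $|\psi|\le\ep^c$. On the annulus, $|\Delta\psi|\le\ep^c$ and $\Psi'\ge c_0$. Since $\Psi'\le2$,
\[\Delta\Phi\ge\Psi''|\nabla\xi_0|^2+\Psi'\big(\chi_0\mu_\sigma+\tfrac14\Delta\varphi_0\big)>0.\]

H\"ormander's theorem \cite{H} says the following. For $Z\in L^2(e^{-\Phi})$, the squared distance from $Z$ to the holomorphic functions in $L^2(e^{-\Phi})$ is at most $\int|2\bar\partial Z|^2e^{-\Phi}/\Delta\Phi$. At infinity $e^{-\Phi}$ behaves like $|z|^{-p(k+1/2)}$, up to a logarithm, and $2<p(k+\frac12)<4$. So these holomorphic functions are the constants.

Take $Z=\Psi'Y+s\Lambda(\xi_0)$, with $s$ real. Then $\bar\partial Z=\Psi'\bar\partial Y+(\Psi''Y+s\Lambda')\bar\partial\xi_0$. By the Cauchy--Schwarz inequality and $|H_{\sigma,\perp}|^2\le2\mu_\sigma\E_\sigma$,
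\[\frac{|2\bar\partial Z|^2}{\Delta\Phi}\le\frac{|\Psi''Y+s\Lambda'|^2}{\Psi''}+\Psi'(2\chi_0\E_\sigma+C_0).\]
Where $\Lambda'=0$, the quotient on the right means $\Psi''|Y|^2$. Replacing $e^{-\Phi}$ by $G$ costs a factor $1+O(\ep^c)$. So
\[\int G|Z|^2-\frac1\M\Big|\int GZ\Big|^2\le(1+\ep^c)\int\Big(G\frac{|\Psi''Y+s\Lambda'|^2}{\Psi''}+4\chi_0V\E_\sigma+C_0V\Big).\]

We expand this, using \eqref{wts}, the bound $G\Psi''\le4V$, and the identities
\[\int GZ=-\M'+s\M\av\Lambda,\qquad\int G(\Lambda'-\Psi'\Lambda)\operatorname{Re}Y=(\M\av\Lambda)'.\]
The result is
\begin{align*}
4\int\big(W|Y|^2-\chi_0V\E_\sigma\big)\le{}&\frac{\M'^2}\M+\M\big(2s\av\Lambda'+C_0s^2+C_0\big)\\
&+C\ep^c\int V(|Y|^2+\chi_0\E_\sigma).
\end{align*}
Choose $s=-\av\Lambda'/C_0$, multiply by $\zeta$ and integrate over $I$. We have $\M'^2/\M=4Mf'^2$, and the last term is $o(M)$ by \eqref{apriori}. Comparison with \eqref{lower} proves the proposition.
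\end{proof}

We next relate $\av\Lambda$ to the thickness of the core. Let $r_*(t)$ be the least $r$ such that $\nu_t$ gives mass at least $1-\delta_1$ to some closed disc of radius $r$. We impose $r\ge\ep$ if $k=1$, and $r\ge\ep^{1+\beta}$ if $k\ge2$. By \eqref{mu} and (H), $r_*\le C\rho$ and $\rho\preceq r_*$. Let $\mathcal B_t$ be the ball of radius $\rho(t)\ep^{-\beta}$ about the point of the core at height $t$.

\begin{lem}\label{size}
Let $t\in I$, and let $\eta$ be determined by $\M=M$.

{\rm(a)} Every ball with centre in $\mathcal B_t$ and radius at least $Cr_*(t)$ is flat.

{\rm(b)} Suppose that $r_0\ge\ep^{1+\beta}$, and that every ball with centre in $\mathcal B_t$ and radius at least $r_0$ is flat. Then $r_*(t)\le C\max(r_0,\ep)$. Moreover, for some $z_0$ and all $z\in D_1$ with $|z-z_0|\ge Cr_0$,
\begin{equation}\label{profile}
\xi_0=k\log|z-z_0|-\log\eta+b(t)+O\Big(\frac{r_0}{|z-z_0|}+|z|\Big)+o(1).
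\end{equation}

{\rm(c)} Let $k=1$. If $r_*(t)>\ep$, then $\rr\ge r_*(t)/C$ on $\mathcal B_t$. In all cases, with $y=\ell^{-1}\log(r_*(t)/\ep)$,
\[\av\Lambda=\frac23\Big(1+\frac{y^2}{1+y}\Big)+o(1).\]

{\rm(d)} Let $k\ge2$, and fix $\omega'>0$. If $r_*(t)\le\ep^{1+\omega'}$, then $\av\Lambda=\Lambda_0+o(1)$, where $\Lambda_0>0$ depends only on $k,p,\Lambda$. If $r_*(t)\ge\ep^{1-\omega'}$, then $\av\Lambda=o(1)$.
\end{lem}

\begin{proof}
(a) Use Lemma \ref{slice} and \eqref{inv}. In $\mathcal B_t$, at all scales $r\le2\rho$ with $\rho\preceq r$, the pair $(\mu,H)$ is $o(1)$-close to $2\pi k(1,e_3)\,\nu_t\otimes dt$. If $r\ge r_*/\delta_1$, this product satisfies the flatness condition with $\delta/2$. Larger balls are flat by (F).

(b) We may assume $r_0\le2\rho$. Apply Lemma \ref{neck} to the rescaled ball $\mathcal B_t$, with vertical direction $n(t)$. For $d\ge\rho\ep^{-\beta/2}$ use \eqref{mu} instead. We find $z_0$ such that
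\[|z-z_0|^2\mu_\sigma\le C(r_0/|z-z_0|)^{2\alpha}+\ep^{\beta/2}\qquad(|z-z_0|\ge Cr_0,\ |z|\le2R_0).\]
This bounds $r_*$. With \eqref{pot}, it also gives \eqref{profile}.

(c) Suppose that $\rr\le r_1$ at a point of $\mathcal B_t$, where $\rho\preceq r_1$. By \eqref{inv}, $\nu_t$ gives mass at least $c_0$ to a disc of radius $8r_1$. Among a bounded number of larger concentric dyadic annuli, there is one whose $\nu_t$-mass is as small as we please. By \eqref{inv} and (C), $u$ is regular there, with small scaled gradient. By (Q), the enclosed flux is close to a positive multiple of $2\pi$. So the enclosed $\nu_t$-mass exceeds $1-\delta_1$. Hence $r_*\le\max(\ep,Cr_1)$, which proves the first assertion.

By (a), formula \eqref{profile} holds with $r_0=Cr_*$. First take $\eta=\vartheta\ep$, with $\vartheta$ constant. The disc $|z-z_0|\le Cr_*$ contributes $O(\ep^2\ell)$ to $\M$. If $r_*>\ep$, this holds because $\varphi\ge\log r_*-C$ there. If $r_*=\ep$, it follows from $G\le C(1+\xi_-)$ and \eqref{pot}.

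The other regions outside $\ell r_*\le|z-z_0|\le1/\ell$ contribute $O(\ep^2\ell\log\ell)$. Therefore
\[\M=2\pi\eta^2e^{-2b}\Big(\int_{y\ell}^\ell\xi\,d\xi+o(\ell^2)\Big).\]
Since $y\le1-\lambda_0+o(1)$, the condition $\M=M$ makes $\eta/\ep$ bounded above and below. The same computation then gives
\[\av\Lambda=\int_y^1s^2ds\Big/\int_y^1s\,ds+o(1),\]
which is the stated formula.

(d) In the first case, \eqref{profile} holds with $r_0=Cr_*$. The disc of radius $\ell r_0$ contributes $o(\ep^2)$ to $\M$. After scaling, $\av\Lambda$ converges to the $G$-average $\Lambda_0$ formed with the function $k\log|z|$.

In the second case, put $r=r_*/2$, and choose $q$ with $p<q<2/(k(1-\delta_1))$. Let $D$ be any disc of radius $r/4$. On $D$ we have
\[\xi_0=k\int_{4D}\log\frac{|z-z'|}r\,d\nu_t(z')+\bar\xi+O(1),\]
with $\bar\xi$ constant and $\nu_t(4D)\le1-\delta_1$. By Jensen's inequality, $\int_De^{-q\xi_0}\le Cr^2e^{-q\bar\xi}$. On the other hand, $\ep^2\ge\int_DG\ge cr^2G(\bar\xi+C)$. So $\bar\xi\to\infty$, uniformly in $D$. Consequently
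\[\int_DG\Lambda\le C\int_De^{-q\xi_0}\le Ce^{-(q-p)\bar\xi}\int_DG=o(1)\int_DG.\]
Sum over a covering of $\C$ with bounded overlap.
\end{proof}

\section{Regularity of minimizers}

We return to the original coordinates. Each plane of Lemma \ref{frame} is labelled by the original height of its core point.

\begin{prop}\label{propag}
Given $k$, there are small $\beta,\delta,\theta>0$ and a number $\omega>0$ such that the following holds for all large $N$. Assume normal position, and that all balls of radius at least $\exp(-e^{-600\omega/\theta}N)$ are flat. Assume that for some $|t_1|\le\theta$ one of the following holds.

{\rm(1)} $\Theta(x)=k$ at a point $x\in B_{10}$ with $x_3=t_1$.

{\rm(2)} All balls with centre in $\{|y_3-t_1|\le\theta/10\}$ and radius at least $\exp(-e^{2\omega}N)$ are flat.

\noindent Then all balls with centre in $\{|y_3|\le\theta\}$ and radius at least $e^{-N}$ are flat.
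\end{prop}

\begin{proof}
Suppose that (F) and (H) hold for some $\ep$. In case (1), $\mu(B_r(x))\ge4\pi kr$ for all $r$. By \eqref{inv}, $r_*(t_1)$ is then within a constant factor of its least allowed value. In case (2), Lemma \ref{size}(b) bounds $r_*(t_1)$. By Lemma \ref{neck}(iii) and Lemma \ref{size}(a), it suffices to show that $r_*(t)=o(e^{-N})$ for $|t|\le\theta$.

\emph{The case $k\ge2$.} Take $\lambda_0=\frac12$, and fix $\beta,\delta,p,\Lambda$ in this order. By Proposition \ref{harnack}, we can choose $\theta$, independently of $\lambda$, so that $\av\Lambda$ oscillates by at most $\Lambda_0/2$ on $[-\theta,\theta]$. Then choose $\omega$ with $e^{2\omega+600\omega/\theta}\le1+\beta$.

Put $\ep=\exp(-e^\omega N)$ and $\rho=\exp(-e^{-600\omega/\theta}N)$. Then (F) and (H) hold, with $\lambda$ constant. We have $r_*(t_1)\le C\ep^{e^\omega}$. By Lemma \ref{size}(d), $\av\Lambda(t_1)=\Lambda_0+o(1)$. Hence $\av\Lambda\ge\Lambda_0/3$ on $[-\theta,\theta]$. By the same lemma, $r_*\le\exp(-e^{\omega/2}N)$ there.

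\emph{The case $k=1$.} Here the constant of Proposition \ref{harnack} is absolute. So there is an absolute $\theta$ with the following property. If (F) holds, (H) holds on $(-2,2)$, and $y(t_1)=o(1)$ in Lemma \ref{size}(c), then $y\le\frac12$ on $[-\theta,\theta]$.

Take $\omega=\log2$ and $\lambda_0=\frac14e^{-600\omega/\theta}$, and then choose $\beta$ and $\delta$. Let $\ep_*=e^{-4N}$. If (F) and (H) hold with $\ep=\ep_*$, then $r_*(t_1)\le C\ep_*$. Hence $r_*\le\ep_*^{1/2}=e^{-2N}$ on $[-\theta,\theta]$, as required.

It remains to find a function $\rho$ for which (F) and (H) hold with $\ep=\ep_*$. We use a number of steps independent of $N$. Take $\ep_0=\ep_*^{\lambda_0},\ep_1,\dots,\ep_n=\ep_*$, with $\ep_i^{1+\beta}\le\ep_{i+1}\le\ep_i$. Take fixed intervals
\[(-4,4)=I_0\Supset I_1\Supset\dots\Supset I_n=(-2,2).\]
For $\ep=\ep_0$, conditions (F) and (H) hold on $I_0$ with $\rho\equiv\ep_0$.

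Suppose that they hold on $I_i$ for $\ep=\ep_i$, and let $r_*$ be the corresponding function. Use Proposition \ref{harnack} and Lemma \ref{size}(c). On an interval $I'$ with $I_{i+1}\Subset I'\Subset I_i$, the function $\log r_*/\log\ep_i$ has a fixed modulus of continuity, up to $o(1)$. So there is $\rho=\ep_{i+1}^\lambda\le\ep_0$, with $\lambda$ of bounded Lipschitz constant, such that:
\begin{itemize}
\item at each $t$, either $\rho(t)=\ep_0$, or $t\in I'$ and $\rho(t)\ge Cr_*(t)$;
\item $\rho\le\ep_{i+1}^{-\beta}r_*$ near $\bar I_{i+1}$.
\end{itemize}
Condition (F) for $\ep_{i+1}$ follows from Lemma \ref{size}(a) and Lemma \ref{neck}(iii). Where $r_*=\ep_i$, we have $\rho\le\ep_{i+1}^{1-2\beta}$. Elsewhere $\rr\ge r_*/C$, by Lemma \ref{size}(c) and Lemma \ref{neck}(ii). So (H) holds on $I_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{BBC}, $u$ is the weak limit of a minimizing sequence in $C^\infty_\gamma$. Points with $\Theta=0$ are regular, by (C). Let $k=\Theta(x_0)>0$, and take the constants of Proposition \ref{propag}.

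Let $N_0$ be large. By Proposition \ref{tangent}, after a translation, rotation and dilation we may assume the following: $x_0=0$, the measures are in normal position, and all balls of radius at least $e^{-N_0}$ are flat.

Let $e^{-N(t)}$ be the supremum of the radii of the non-flat balls with centre at height $t$. Put $N(t)=\infty$ if there are none. Define $N_i=2^iN_0$, $a_0=1$ and $a_{i+1}=a_i-N_i^{-1/2}\ge\frac12$. We show by induction that
\begin{equation}\label{ind}
N(t)\ge N_i\qquad\text{for }|t|\le a_i.
\end{equation}

Assume \eqref{ind} up to the index $i$, and suppose that it fails for $i+1$. Choose $t_*$ which minimizes $\log N(t)+N_i|t|$ on $[-a_i,a_i]$, up to an error $\omega$. Put $N_*=N(t_*)\in[N_i,\infty)$. Then $|t_*|\le a_{i+1}+C/N_i$, and
\begin{equation}\label{pick}
\log N(t)\ge\log N_*-\omega+N_i(|t_*|-|t|)\qquad(|t|\le a_i).
\end{equation}

By \eqref{ind} for the indices up to $i$, Lemma \ref{neck} applies at height $t_*$ with $\rho=2e^{-N_i}$. Put $h=5\omega/(\theta N_i)$. Translate $(z_*(t_*),t_*)$ to the origin, and dilate by $1/h$. By Lemma \ref{neck}(i), the new measures are in normal position, with $\delta'$ independent of $i$.

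We check the hypotheses of Proposition \ref{propag} with $N=N_*$. Note that $\log(1/h)=o(N_*)$. For $|t-t_*|\le100h$, inequality \eqref{pick} gives $\log N(t)\ge\log N_*-\omega-500\omega/\theta$. This is more than the first hypothesis requires.

If $|t_*|\le4\omega/N_i$, then (1) holds with $x=x_0$. Indeed, $x_0$ lies in the rescaled ball $B_{10}$ by Lemma \ref{neck}(ii). Otherwise, move from $t_*$ towards $0$ by $4\omega/N_i$. Within distance $\theta h/10$ of this height, \eqref{pick} gives $\log N(t)\ge\log N_*+\frac52\omega$. So (2) holds.

By the definition of $N_*$, there is a non-flat ball at height $t_*$ with radius at least $\frac12e^{-N_*}$. By Lemma \ref{neck}(iii), its centre is within $Ce^{-N_i}$ of $(z_*(t_*),t_*)$. After the dilation its radius exceeds $e^{-N_*}$. This contradicts Proposition \ref{propag}, and proves \eqref{ind}.

Thus all balls with centre in $\{|t|\le\frac12\}$ are flat. For $|t|\le\frac14$ we may therefore let $\rho\to0$ in Lemma \ref{neck}. We obtain a Lipschitz graph $z=z_*(t)$, outside which all points are regular and $|\nabla u|\le|z-z_*(t)|^{-\beta}$. Hence $\nabla u\in L^4$ near $x_0$, and $u$ is continuous there. A continuous harmonic map into $S^2$ is real analytic.
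\end{proof}

\begin{proof}[Proof of Theorem \ref{chords}]
Let $\Theta(x_0)=k>0$. We have just seen that, near $x_0$, the current $\mathcal L$ is supported in a Lipschitz graph. Since $u$ is smooth and harmonic, $H[u]$ and $T[u]$ are divergence free.

So $\partial\mathcal L=0$ by (A) and (B), and $\mathcal L$ is the graph with constant multiplicity. Let $n$ be its unit tangent. Applying \eqref{alg} to the singular parts gives $T-T[u]=2\pi\,n\otimes n\,\|\mathcal L\|$. This tensor is divergence free, so $n$ is constant. Thus the graph is a segment, and the multiplicity is $k$.

The support of $\mathcal L$ is therefore a relatively closed subset of $\Omega$ which is locally an open segment. It is a locally finite union of disjoint chords, and (B) gives the theorem.
\end{proof}

\end{document}
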